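\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}_0}
\newcommand{\En}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\inprod}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gaussian fluctuations of Coulomb and Riesz gases]{On Stein's method
and Gaussian fluctuations of Coulomb and Riesz gases in almost every
external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The electric potential of a Coulomb gas is expected to fluctuate like a
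Gaussian free field. In dimensions three and higher, at fixed temperature,
this has been known only conditionally. It is proved here for almost every
external field, at every temperature, and for every Riesz interaction
$|x|^{-s}$, $0<s<d$, on $\R^d$. For the Coulomb gas of $N$ particles, a random
perturbation of a given field of size $\epsilon\gg N^{-2/d}$ is enough. The
proof uses integration by parts and the multivariate form of Stein's
method. Two abstract approximation theorems are proved: one
expresses the error in a Stein identity through a variance,
and the other bounds that variance on average over an exponential family.
For a prescribed, unperturbed field the problem is reduced to a variance
bound. That bound is left open at fixed temperature, and it is shown that it
can fail when the temperature tends to zero.
\end{abstract}
\maketitle

\section{Introduction}

Stein's method of exchangeable pairs \cite{Ste} shows that a random variable
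is nearly Gaussian by examining its response to a small random change of the
underlying configuration. Chatterjee and Meckes \cite{CM} gave a version for
random vectors, and Reinert and R\"ollin \cite{RR} allowed the linear
regression on which it rests to be governed by a matrix. Meckes \cite{Mec}
combined the two in a form suited to continuous models. There one has
exchangeable pairs $(W,W_h)$, indexed by a step size $h\to0$, such that for a
suitable normalization $\lambda(h)$,
\begin{align}
\lambda(h)^{-1}\E\big[W_h-W\,\big|\,W\big]&\longrightarrow-\Lambda W+E,
\label{lin}\\
\lambda(h)^{-1}\E\big[(W_h-W)(W_h-W)^T\,\big|\,W\big]&\longrightarrow
2\Lambda\Sigma+E'.\label{quad}
\end{align}
The distance from $W$ to the Gaussian law with covariance $\Sigma$ is then
controlled by $\E|E|$ and the mean Hilbert--Schmidt norm of $E'$. For Haar
measure or Laplace eigenfunctions, \eqref{lin} comes from an exact identity.
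This paper concerns a model in which an analogue of the error in \eqref{lin} is the whole
difficulty.

Let $0<s<d$ and $g(x)=|x|^{-s}$. The Riesz gas with external field $V$ and
inverse temperature $\beta$ is the probability measure on $(\R^d)^N$ with
density proportional to
\begin{equation}\label{gas}
\exp\Big(-\beta N^{-s/d}\Big[\sum_{i<i'}g(x_i-x_{i'})
+N\sum_iV(x_i)\Big]\Big).
\end{equation}
With this scaling, neighboring particles have interaction energy of order
$\beta$. The Coulomb gas is the case $d\ge3$, $s=d-2$, in which
$-\Delta g=c_d\delta_0$. For it, the physics of screening (see \cite{Mar})
predicts that if $\xi$ is smooth and supported inside the region filled by
the particles, then
\begin{equation}\label{conj}
\sqrt\beta\,N^{\frac1d-\frac12}\Big(\sum_i\xi(x_i)-\E\sum_i\xi(x_i)\Big)
\Longrightarrow\mathfrak N\Big(0,\frac1{c_d}\int|\nabla\xi|^2\Big).
\end{equation}
Equivalently, the potential $\sum_ig(\cdot-x_i)$ fluctuates like a Gaussian
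free field.

For logarithmic interactions the corresponding statement is a theorem. On the
line it goes back to Johansson \cite{Joh}, and Lambert, Ledoux and Webb
\cite{LLW} proved it by Stein's method. In the plane it is due to Rider and
Vir\'ag \cite{RV} and Ameur, Hedenmalm and Makarov \cite{AHM} at the
determinantal temperature, and to Lebl\'e and Serfaty \cite{LS} and
Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} at all temperatures. Much
less is known for $s>0$. Boursier \cite{Bou} treated the Riesz gas on the
circle, and Peilen and Serfaty \cite{PS} obtained a central limit theorem for
small $s$ at small mesoscopic scales. For Coulomb gases with $d\ge3$, the
closest result is that of Serfaty \cite{Ser1}, which is conditional; in
particular it assumes the absence of a phase transition. The obstacle is a
quadratic term in the loop equation. Estimating it directly bounds the
fluctuations by $N^{s/d}$, which is the square of their predicted size. See
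\cite{Ser2} for an account of the problem. To our knowledge, \eqref{conj} has
not been proved unconditionally for any fixed $\beta$.

Our aim is to prove \eqref{conj}, and its analogue for every $0<s<d$, for
typical external fields. In the Coulomb case with $\beta$ fixed, the main
result (Theorem \ref{main}) reads as follows. Let $D_N(t)$ be the total
variation distance between the two sides of \eqref{conj} when the external
field is $V+t\xi$. Then for all small $\epsilon$,
\begin{equation}\label{intro-main}
\frac1{2\epsilon}\int_{-\epsilon}^{\epsilon}D_N(t)^2\,dt
\le\frac{C}{\epsilon N^{2/d}}.
\end{equation}
There is no hypothesis on $\beta$ or on the phase of the system, and the
constant is uniform as $\beta\to\infty$. The theorem is multivariate. It
implies that for almost every member of an infinite-dimensional family of
fields, the potential converges to the Gaussian free field, in the sense of
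finite-dimensional distributions, along a set of $N$ of density one.

The average over $t$ cannot simply be removed from such a statement. We show
that \eqref{conj} fails for $V(x)=|x|^2/2$ if $\beta\to\infty$ fast enough.
Whether \eqref{conj} holds for each prescribed $V$ at fixed $\beta$ is not
decided here, although Theorem \ref{every} reduces this to an upper bound on
the variance. Mesoscopic test functions are not treated.

The argument can be summarized briefly. Move all the particles a short
distance along a vector field. The response $S$ of the log-density to this
motion has a second moment which can be computed, and so does its correlation
with the linear statistic $W$. This gives the predicted variance as a
\emph{lower} bound for $\var W$, and shows that the excess variance is
essentially $\E|W-S|^2$, an analogue of the error in \eqref{lin}. On the other hand,
$\var W$ is a derivative in $t$ of the mean of the linear statistic. Its
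average over $t$ is therefore determined by a law of large numbers, and it
equals the predicted value. Hence the excess is small for most $t$.

Several ingredients are borrowed. Transporting the particles is the method of
\cite{Joh,LS}. The lower bound is the Cram\'er--Rao inequality, known in this
context as the classical Bogoliubov inequality \cite{Mer}. Converting near
equality in a variance inequality into a Stein identity is done, for other
purposes, by Courtade and Fathi \cite{CF}. Averaging over a perturbation in
order to exploit convexity of the free energy is standard for spin glasses
\cite{GG}. Lemma \ref{kernel} is a version, for smooth coefficients, of the
commutator estimates of \cite{LS,NRS,RS,HRS}, and it splits the kernel into
scales as in \cite{HRS}. The new point is that the averaged upper bound meets
the lower bound exactly.

Section \ref{theorems} contains the two abstract theorems. In Section
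\ref{examples} they are applied first to the potential in the bulk of the
gas, and then to arbitrary smooth linear statistics, including those that
reach the boundary.

\subsection{Notation and conventions}

The vector $Z$ is standard Gaussian in $\R^k$, and
$\mathfrak N(0,\Sigma)$ is the law of $\Sigma^{1/2}Z$. We write $d_W$ for the
Wasserstein distance, defined by $1$-Lipschitz test functions, and $d_{TV}$
for the total variation distance. The operator and Hilbert--Schmidt norms are
$\|\cdot\|_{op}$ and $\|\cdot\|_{H.S.}$. The average of a function of $t$ over
the cube $[-\epsilon,\epsilon]^k$ is denoted $\Av_\epsilon$.

The ball of radius $R$ about the origin is $B_R$, and
$\hat f(q)=\int e^{-iq\cdot x}df(x)$. For an open set $\Omega$,
$$\D(\Omega)=\Big\{\nu\in C_c^\infty(\Omega):\int\nu=0\Big\}.$$
If $\Omega$ is connected, every element of $\D(\Omega)$ is the divergence of
a smooth vector field with compact support in $\Omega$. The energy inner
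product is
$$\inprod{\nu}{\nu'}_g=\iint g(x-y)\nu(x)\nu'(y)\,dx\,dy.$$
It is positive definite because $\hat g(q)$ is a positive multiple of
$|q|^{s-d}$. Constants $c,C$ may change from line to line, and never depend
on $N$ or $\beta$.

\section{Abstract Approximation Theorems}\label{theorems}

We first describe a pair to which the hypothesis of this section is related.
Let $X$ have a smooth positive density $p$ on an open subset of Euclidean
space, let $W=W(X)\in\R^k$, and let $U_1,\ldots,U_k$ be vector fields. Put
$$S_j=-\frac{\dv(pU_j)}{p},\qquad T_{jl}=U_jW_l.$$
Choose $j$ and a sign at random, follow the flow of $\pm U_j$ for time $h$,
and accept the move by the Metropolis rule. This produces an exchangeable
pair. With $\lambda(h)=h^2/2k$, and conditioning on $X$, the left sides of
\eqref{lin} and \eqref{quad} tend to $\sum_jU_j^2W-T^TS$ and $2T^TT$. If $T$
is nearly a constant matrix $\Sigma$, then \eqref{quad} holds with
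$\Lambda=\Sigma$, and \eqref{lin} asks that $S$ be close to $W$.

To first order in $h$, exchangeability is the integration by parts formula
$\E[S_jF]=\E[U_jF]$. For functions of $W$ it says that
\begin{equation}\label{pair}
\E\big[S_jF(W)\big]=\sum_{l=1}^k\E\big[T_{jl}\,\partial_lF(W)\big],
\qquad 1\le j\le k,
\end{equation}
whenever $F\in C^1(\R^k)$ has bounded gradient. Only this identity
is used, so the theorems are stated in terms of \eqref{pair}. They rely on the
following coordinate-free bounds, which are those of \cite[Lemma 2]{Mec} up
to a constant.

\begin{lemma}\label{stein}
Let $\Sigma$ be positive definite, and let $\phi:\R^k\to\R$ be smooth and
$1$-Lipschitz with bounded second derivatives. There is a $C^2$ solution $h$
of
$$\inprod{x}{\nabla h(x)}-\inprod{\hess h(x)}{\Sigma}_{H.S.}
=\phi(x)-\E\phi(\Sigma^{1/2}Z)$$
with $|\nabla h|\le1$ and $\|\hess h\|_{H.S.}\le\|\Sigma^{-1/2}\|_{op}$.
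\end{lemma}

\begin{proof}
Put $Z_{x,u}=\sqrt u\,x+\sqrt{1-u}\,\Sigma^{1/2}Z$. By \cite[Lemma 1]{Mec},
the function
$$h(x)=\int_0^1\frac{\E\phi(Z_{x,u})-\E\phi(\Sigma^{1/2}Z)}{2u}\,du$$
solves the equation. Differentiation and a Gaussian integration by parts give
$$\nabla h(x)=\int_0^1\frac{\E\nabla\phi(Z_{x,u})}{2\sqrt u}\,du,\qquad
\hess h(x)=\int_0^1
\frac{\E\big[\Sigma^{-1/2}Z\,\nabla\phi(Z_{x,u})^T\big]}{2\sqrt{1-u}}\,du.$$
Thus $|\nabla h|\le1$, and for every matrix $A$,
\[|\inprod{\hess h}{A}_{H.S.}|\le\E|A^T\Sigma^{-1/2}Z|
\le\|\Sigma^{-1/2}\|_{op}\|A\|_{H.S.}.\qedhere\]
\end{proof}

\begin{thm}\label{abs1}
Let $W$ and $S$ be square-integrable random vectors in $\R^k$ and $T$ an
integrable random matrix, satisfying \eqref{pair}. Let $\Sigma$ be positive
definite, and suppose that
\begin{enumerate}
\item[(i)] $\E\|T-\Sigma\|_{H.S.}\le a_1$;
\item[(ii)] $\E|S|^2-2\E\tr T+\tr\Sigma\le a_2$.
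\end{enumerate}
Then $\E|W-S|^2\le\E|W|^2-\tr\Sigma+a_2$, and
$$d_W(W,\Sigma^{1/2}Z)^2\le2\big(\E|W|^2-\tr\Sigma+a_2\big)
+2\|\Sigma^{-1/2}\|_{op}^2\,a_1^2.$$
\end{thm}

\begin{proof}
Taking $F(w)=w_j$ in \eqref{pair} gives $\E[S_jW_j]=\E T_{jj}$. Hence
$$\E|W-S|^2=\E|W|^2-2\E\tr T+\E|S|^2,$$
and the first claim follows from (ii). By Gaussian smoothing, $d_W$ may be
computed with the test functions of Lemma \ref{stein}. Apply \eqref{pair} with
$F=\partial_jh$ and sum over $j$ to get
$$\E\phi(W)-\E\phi(\Sigma^{1/2}Z)=\E\inprod{W-S}{\nabla h(W)}
+\E\inprod{T-\Sigma}{\hess h(W)}_{H.S.}.$$
The right side is at most $\E|W-S|+\|\Sigma^{-1/2}\|_{op}a_1$ in absolute
value.
\end{proof}

The next theorem replaces the hypothesis on the variance by one on the mean.

\begin{thm}\label{abs2}
Let $Y$ be a bounded random vector in $\R^k$ and let $\kappa,\epsilon>0$. For
$t\in[-\epsilon,\epsilon]^k$, let $\P_t$ be the probability measure
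proportional to $e^{-\kappa\inprod{t}{Y}}\P$, and let $W_t$ denote $Y-\E_tY$
under $\P_t$. Suppose that for each such $t$ there are $S$ and $T$ for which
$W_t$ satisfies the hypotheses of Theorem \ref{abs1}, with $\Sigma,a_1,a_2$
independent of $t$. Suppose also that for some fixed $m\in\R^k$,
\begin{enumerate}
\item[(iii)] $\big|\kappa^{-1}\E_tY_j-m_j+(\Sigma t)_j\big|\le a_3$ for all
$j$ and $t$.
\end{enumerate}
Then $\Av_\epsilon\var_tY_j\le\Sigma_{jj}+a_3/\epsilon$, and
$$\Av_\epsilon\,d_W(W_t,\Sigma^{1/2}Z)^2\le
2\Big(\frac{ka_3}{\epsilon}+a_2\Big)+2\|\Sigma^{-1/2}\|_{op}^2\,a_1^2.$$
\end{thm}

\begin{proof}
We have $\partial_{t_j}\big(\kappa^{-1}\E_tY_j\big)=-\var_tY_j$. Integrate
over $t_j\in[-\epsilon,\epsilon]$ with the other coordinates fixed, and use
(iii) at the two endpoints. This gives
$$\int_{-\epsilon}^\epsilon\var_tY_j\,dt_j\le2\epsilon\Sigma_{jj}+2a_3,$$
which proves the first claim. Summing over $j$ yields
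$\Av_\epsilon\E_t|W_t|^2\le\tr\Sigma+ka_3/\epsilon$. Now average the
conclusion of Theorem \ref{abs1}.
\end{proof}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Let $k=1$ and $\Sigma=\sigma^2$. For continuous $\phi$ with values in
$[0,1]$, the bounded solution of $\sigma^2F'-xF=\phi-\E\phi(\sigma Z)$ has
$|F|\le\sqrt{\pi/2}/\sigma$ and $|F'|\le2/\sigma^2$ (see \cite{Ste}). Thus
$$d_{TV}(W,\sigma Z)\le\sqrt{\pi/2}\,\sigma^{-1}\E|W-S|+2\sigma^{-2}a_1,$$
and both theorems hold for $d_{TV}$, up to a factor depending on $\sigma$.
\item Condition (iii) concerns $\E_tY$ on the scale $\kappa\epsilon$, which
may be far larger than the fluctuations of $Y$. This is why it can be
verified without any information on decay of correlations.
\end{enumerate}

\section{Examples}\label{examples}

\subsection{The Riesz gas}

Fix $d\ge1$ and $0<s<d$. The following is assumed from now on.

\medskip
\noindent{\bf (A)} {\it The field $V$ is continuous and $V(x)\ge c|x|-C$.
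There are a bounded, compactly supported probability density $\mu$ and a
constant $c_V$ such that
$$\zeta:=g*\mu+V-c_V$$
is non-negative and vanishes on $\supp\mu$. The set $\Omega$ is open and
connected, and $\mu$ is smooth and positive on it.}
\medskip

The condition on $\zeta$ says that $\mu$ is the equilibrium measure. For the
Coulomb kernel and smooth $V$ of the stated growth, such a $\mu$ always
exists, and $\Omega$ may be any connected open subset of $\supp\mu$ on which
$\Delta V>0$; see \cite{Ser2}. For any $s$, every smooth compactly supported
density occurs as $\mu$: choose $\zeta$ and put $V=\zeta-g*\mu$.

Let $\mu_N=\frac1N\sum_i\delta_{x_i}$, and set
$$\theta=\beta N^{1-s/d},\qquad\kappa=\sqrt{N\theta},\qquad
\delta=(1+\beta^{-1})N^{s/d-1}.$$
We assume throughout that $\theta\ge2$, and otherwise $\beta$ may depend on
$N$ in any way. Note that $\theta^{-1}\le\delta$. The law $\P$ in \eqref{gas}
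has density proportional to $e^{-\kappa^2H}$, where
$$H=\frac1{N^2}\sum_{i<i'}g(x_i-x_{i'})+\int V\,d\mu_N.$$
Put $f=\mu_N-\mu$, and for a kernel $K$ write
$$[K]=\iint_{x\ne y}K(x,y)\,df(x)\,df(y).$$
Expanding $\mu_N=\mu+f$ and regarding $g$ as the kernel $g(x-y)$ gives
\begin{equation}\label{split}
H=H_0+\frac12[g]+\int\zeta\,d\mu_N,\qquad
H_0:=\frac12\|\mu\|_g^2+\int V\mu.
\end{equation}

To replace $[g]$ by a non-negative quantity, let $\eta=N^{-1/d}$ and split
$$g(x)=\frac1{\Gamma(s)}\int_0^\infty e^{-|x|/r}\,\frac{dr}{r^{s+1}}
=g^\eta(x)+g_\eta(x),$$
where $g^\eta$ is the integral over $r<\eta$ and $g_\eta$ is the integral over
$r\ge\eta$. Then $g^\eta\ge0$, and $g^\eta(x)\ge c|x|^{-s}$ for
$|x|\le2\eta$. Both $\int g^\eta$ and $g_\eta(0)/N$ are constant multiples of
$\eta^{d-s}=N^{s/d-1}$. Moreover,
\begin{equation}\label{parseval}
\iint e^{-|x-y|/r}df(x)df(y)
=c\,r^d\int\frac{|\hat f(q)|^2}{(1+r^2|q|^2)^{(d+1)/2}}\,dq\ge0.
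\end{equation}
Consequently each of the four terms of
$$\En:=\iint g_\eta(x-y)\,df\,df+\frac1{N^2}\sum_{i\ne i'}g^\eta(x_i-x_{i'})
+2\int\zeta\,d\mu_N+\eta^{d-s}$$
is non-negative. Since $\mu$ is bounded, \eqref{split} shows that
\begin{equation}\label{compare}
\big|\En-2(H-H_0)\big|\le C\eta^{d-s}.
\end{equation}

Fix $R\ge1$ so large that $\supp\mu\subset B_{R/2}$ and $\zeta\ge1$ outside
$B_{R/2}$. Then
\begin{equation}\label{outside}
\mu_N(B_{R/2}^c)\le\min(1,\En).
\end{equation}
The first lemma shows that $\En$ controls every kernel with the same kind of
singularity as $g$.

\begin{lemma}\label{kernel}
Let $K$ be smooth off the diagonal and vanish unless $x\in B_R$ or
$y\in B_R$. Suppose that $|K(x,y)|\le A|x-y|^{-s}$ everywhere, and that
$$\big|\partial_x^\alpha\partial_z^\gamma\{K(x,x+z)\}\big|
\le A|z|^{-s-|\gamma|}$$
for $x,x+z\in B_{3R}$ and $|\alpha|,|\gamma|\le2d+2$. Then
$|[K]|\le CA\En$. Furthermore, for bounded smooth $\phi$,
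\begin{equation}\label{linear}
\Big|\int\phi\,df\Big|\le C_\phi\sqrt\En,
\end{equation}
where $C_\phi$ is controlled by $\sup|\phi|$ and finitely many derivatives of
$\phi$ on $B_R$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_{3R})$ take values in $[0,1]$ and equal $1$ on
$B_{2R}$. The kernel $(1-\chi(x)\chi(y))K$ vanishes unless one variable is in
$B_R$ and the other is outside $B_{2R}$. It is therefore bounded by $A$, and
contributes at most $CA\En$ by \eqref{outside}. So we may assume that $K$ is
supported in $B_{3R}\times B_{3R}$.

Choose a smooth radial $\varrho\ge0$, supported in $\{1\le|z|\le2\}$, with
$\int_0^\infty\varrho(z/r)\,dr/r=1$ for $z\ne0$. Put
$K_r(x,y)=K(x,y)\varrho((y-x)/r)$. Then
$$K=K^\eta+\int_\eta^{6R}K_r\,\frac{dr}r,\qquad
|K^\eta(x,y)|\le CA\,g^\eta(x-y),$$
because $K^\eta$ is supported where $|x-y|\le2\eta$. It follows that
$$|[K^\eta]|\le CA\Big(\frac1{N^2}\sum_{i\ne i'}g^\eta(x_i-x_{i'})
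+3\|\mu\|_\infty\int g^\eta\Big)\le CA\En.$$

The function $k_r(x,z)=K_r(x,x+z)$ is smooth and supported in
$B_{3R}\times\overline B_{2r}$, and
$|\partial_x^\alpha\partial_z^\gamma k_r|\le CAr^{-s-|\gamma|}$. Hence
$$|\hat k_r(p,q)|\le CA\,r^{d-s}(1+|p|)^{-2d-2}(1+r|q|)^{-d-1}.$$
Since $K_r$ vanishes near the diagonal, Fourier inversion gives
$$|[K_r]|\le C\iint|\hat k_r(p,q)|
\big(|\hat f(q)|^2+|\hat f(q-p)|^2\big)\,dp\,dq.$$
For $r\le6R$ we have $1+r|q-p|\le C(1+|p|)(1+r|q|)$. Using this in the second
term, and then \eqref{parseval}, we get
$$|[K_r]|\le CA\,r^{d-s}\int\frac{|\hat f(q)|^2}{(1+r|q|)^{d+1}}\,dq
\le CA\,r^{-s}\iint e^{-|x-y|/r}df\,df.$$
The integral of the right side against $dr/r$ over $r\ge\eta$ is
$CA\iint g_\eta\,df\,df$. This proves the first claim.

For \eqref{linear}, a cutoff and \eqref{outside} reduce the problem to $\phi$
supported in $B_R$. Then $K(x,y)=\phi(x)\phi(y)$ satisfies the hypotheses,
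and
$$\Big(\int\phi\,df\Big)^2=[K]+\frac1N\int\phi^2d\mu_N.$$
Finally, $1/N\le\eta^{d-s}\le\En$.
\end{proof}

Given bounded smooth functions $\xi_1,\ldots,\xi_k$, define
$$Y_j=\kappa\int\xi_j\,d\mu_N=\sqrt\beta\,N^{-s/2d}\sum_i\xi_j(x_i),\qquad
\xi_t=\sum_jt_j\xi_j.$$
The measure $\P_t$ of Theorem \ref{abs2} is then the gas with external field
$V+\xi_t$. In the next lemma, $\En$ is still defined by $V$ and $\mu$.

\begin{lemma}\label{energy}
$\E_t\En\le C(\delta+|t|^2)$. In particular $\E\En\le C\delta$.
\end{lemma}

\begin{proof}
Let $H_t=H+\int\xi_t\,d\mu_N$. The density $p$ of $\P_t$ minimizes
$\kappa^2\int H_tp+\int p\log p$ among probability densities. For the
competitor $\mu^{\otimes N}$, the mean of $H_t$ is at most
$H_0+\int\xi_t\mu$, and the entropy term is at most $N\log\|\mu\|_\infty$.
Also, the relative entropy of $p$ with respect to the product density
proportional to $\prod_ie^{-\zeta(x_i)}$ is non-negative, so
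$$\int p\log p\ge-N\,\E_t\!\int\zeta\,d\mu_N-N\log\int e^{-\zeta}.$$
Dividing by $\kappa^2=N\theta$ gives
$$\E_t\Big[H-H_0+\int\xi_t\,df\Big]\le
\frac1\theta\Big(C+\E_t\!\int\zeta\,d\mu_N\Big)
\le\frac C\theta+\frac14\E_t\En.$$
By \eqref{compare} and \eqref{linear},
$\frac14\E_t\En\le C\delta+C|t|\sqrt{\E_t\En}$. Since $\E_t\En$ is finite,
the lemma follows.
\end{proof}

We now construct the vector fields. Given $\nu\in\D(\Omega)$, choose a smooth
vector field $J$, compactly supported in $\Omega$, with $\dv J=-\nu$. Set
$$\psi=\frac J\mu,\qquad
\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i},\qquad
\tilde\nu=-\dv(\psi\nu)\in\D(\Omega).$$

\begin{lemma}\label{transport}
At every configuration of distinct points,
\begin{align}
\partial_\psi H&=\int g*\nu\,df+O(\En),\label{first}\\
\partial_\psi^2H&=\|\nu\|_g^2
+\int\big(2\psi\cdot\nabla(g*\nu)+g*\tilde\nu\big)\,df+O(\En).\label{second}
\end{align}
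The implied constants depend on $\psi$ only through bounds on finitely many
derivatives.
\end{lemma}

\begin{proof}
Let $\Phi_u$ be the flow of $\psi$. It is the identity outside a compact
subset of $\Omega$, so $\zeta\circ\Phi_u=\zeta$. The function
$\rho_u=(\Phi_u)_\#\mu-\mu$ is smooth and supported in $\supp\psi$. By the
continuity equation, its value and first two derivatives at $u=0$ are $0$,
$\nu$ and $\tilde\nu$. Moving the particles by $\Phi_u$ replaces $f$ by
$(\Phi_u)_\#f+\rho_u$. By \eqref{split}, the energy of the moved configuration
is
$$H_0+\int\zeta\,d\mu_N+\frac12\big[g(\Phi_ux-\Phi_uy)\big]
+\int(g*\rho_u)\circ\Phi_u\,df+\frac12\|\rho_u\|_g^2.$$

Let $D=\psi(x)\cdot\nabla_x+\psi(y)\cdot\nabla_y$. As $\psi$ and
$(\psi\cdot\nabla)\psi$ are Lipschitz, the kernels $Dg$ and $D^2g$ are
$O(|x-y|^{-s})$. We may therefore differentiate under the integrals at $u=0$.
This gives \eqref{first} and \eqref{second} with the error terms
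$\frac12[Dg]$ and $\frac12[D^2g]$.

In the coordinates $x$ and $z=y-x$,
$$D=\psi(x)\cdot\nabla_x+\big(\psi(x+z)-\psi(x)\big)\cdot\nabla_z.$$
This is a combination of the operators $\partial_{x_a}$ and
$z_a\partial_{z_b}$ with smooth coefficients. Each of these preserves the
family of estimates
$|\partial_x^\alpha\partial_z^\gamma K|\le C_{\alpha\gamma}|z|^{-s-|\gamma|}$
on bounded sets. Also $Dg$ and $D^2g$ vanish unless $x$ or $y$ lies in
$\supp\psi$. So Lemma \ref{kernel} applies to both.
\end{proof}

Take $U=\kappa^{-1}\partial_\psi$. The associated random variable $S$ is
$$S=\kappa\Big(\partial_\psi H-\frac1\theta\int\dv\psi\,d\mu_N\Big).$$
Let $F$ be $C^1$ on configurations of distinct points, with $F$ and $UF$
bounded by a polynomial in $G=\sum_{i<i'}g(x_i-x_{i'})$. Then
\begin{equation}\label{ibp}
\E[SF]=\E[UF].
\end{equation}
To see this, change variables by $\Phi_u$ in $\int Fe^{-\kappa^2H}$ and
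differentiate at $u=0$. For $|u|\le1$ the flow changes $G$ by at most a
bounded factor and $V$ by a bounded amount, so the decay of the density in
$G$ justifies the differentiation. The choices $F=1$ and $F=S$ give
\begin{equation}\label{moments}
\E\,\partial_\psi H=O(\theta^{-1}),\qquad
\E S^2=\E\,\partial_\psi^2H+O(\theta^{-1}).
\end{equation}

Starting from $\nu_1,\ldots,\nu_k\in\D(\Omega)$, this construction gives
$\psi_j$, $U_j$ and $S_j$. By \eqref{ibp}, the identity \eqref{pair} holds
for $W=Y-\E Y$, with
\begin{equation}\label{T}
T_{jl}=U_jY_l=\int\nu_j\xi_l+\int\psi_j\cdot\nabla\xi_l\,df.
\end{equation}
The same holds under $\P_t$, with $H_t$ in place of $H$ in the definition of
$S$ and in \eqref{moments}.

\subsection{The potential in the bulk}

Let $\nu_1,\ldots,\nu_k\in\D(\Omega)$ be linearly independent, and take
\begin{equation}\label{bulk}
\xi_j=g*\nu_j,\qquad\Sigma_{jl}=\inprod{\nu_j}{\nu_l}_g.
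\end{equation}
Thus $Y_j$ is the rescaled potential $\sum_ig(\cdot-x_i)$ tested against
$\nu_j$, and $\Sigma$ is the covariance of the Gaussian field with kernel
$g$. In the Coulomb case every $\xi\in C_c^\infty(\Omega)$ has this form, with
$\nu=-c_d^{-1}\Delta\xi$ and $\|\nu\|_g^2=c_d^{-1}\int|\nabla\xi|^2$.

Combining \eqref{first}, \eqref{moments} and Lemma \ref{energy} shows that
for every $\nu\in\D(\Omega)$,
\begin{equation}\label{mean}
\Big|\E\int g*\nu\,df\Big|\le C\delta.
\end{equation}
By \eqref{T} and \eqref{linear},
$$\E\|T-\Sigma\|_{H.S.}\le C\sqrt\delta.$$
Next insert \eqref{second} into \eqref{moments} and subtract twice \eqref{T}.
The terms containing $\psi_j\cdot\nabla\xi_j$ cancel, leaving
\begin{equation}\label{cancel}
\E S_j^2-2\E T_{jj}+\Sigma_{jj}=\E\int g*\tilde\nu_j\,df+O(\delta)=O(\delta).
\end{equation}
The last step is \eqref{mean} for $\tilde\nu_j$, for which one may take
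$J=\psi_j\nu_j$. So the hypotheses of Theorem \ref{abs1} hold with
$a_1=C\sqrt\delta$ and $a_2=C\delta$. Since $\E(W_j-S_j)^2\ge0$,
\eqref{cancel} also bounds each variance from below. This establishes the
following result, in which the field is not perturbed.

\begin{thm}\label{every}
Assume {\rm(A)} and \eqref{bulk}. Then $\var Y_j\ge\Sigma_{jj}-C\delta$ for
each $j$, and
$$d_W\big(Y-\E Y,\Sigma^{1/2}Z\big)^2\le
2\sum_{j=1}^k\big(\var Y_j-\Sigma_{jj}\big)+C\delta.$$
\end{thm}

The constants so far depend only on $d$, $s$, $\zeta$, $R$, the $\nu_j$, an
upper bound for $\mu$, and bounds for finitely many derivatives of $\mu$ and
$1/\mu$ on the supports of the fields $J_j$.

Now choose $\epsilon_0\in(0,1]$ with $\epsilon_0\sum_j|\nu_j|\le\mu/2$. For
$t\in[-\epsilon_0,\epsilon_0]^k$, put
$$\mu_t=\mu-\sum_jt_j\nu_j.$$
This is a probability density between $\mu/2$ and $3\mu/2$, and
$g*\mu_t+V+\xi_t=g*\mu+V$. Hence $V+\xi_t$ satisfies (A) with density
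$\mu_t$ and with the same $\zeta$ and $\Omega$. All of the estimates above
therefore hold for $\P_t$, with $\mu_t$ in place of $\mu$, uniformly in $t$.
The matrix $\Sigma$ does not change. In particular, \eqref{mean} becomes
$$\kappa^{-1}\E_tY_j=\int\xi_j\mu_t+O(\delta)
=\int\xi_j\mu-(\Sigma t)_j+O(\delta),$$
which is condition (iii) with $a_3=C\delta$. Theorem \ref{abs2}, the remark
following it, and the lower bound in Theorem \ref{every} now give the main
result.

\begin{thm}\label{main}
Let $d\ge1$ and $0<s<d$, and assume {\rm(A)} and \eqref{bulk}. Let $W_t$ be
the vector with components
$$\sqrt\beta\,N^{-s/2d}\Big(\sum_i\xi_j(x_i)-\E_t\sum_i\xi_j(x_i)\Big),
\qquad1\le j\le k,$$
for the gas with external field $V+\sum_jt_j\xi_j$. There is a constant $C$
such that for all $N$, all $\beta\ge2N^{s/d-1}$ and all
$0<\epsilon\le\epsilon_0$,
$$\Av_\epsilon\Big[d_W(W_t,\Sigma^{1/2}Z)^2
+\sum_j|\var_tY_j-\Sigma_{jj}|\Big]
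\le\frac{C(1+\beta^{-1})}{\epsilon\,N^{1-s/d}}.$$
If $k=1$, the same bound holds with $d_{TV}$ in place of $d_W$.
\end{thm}

The case $s=d-2$, $k=1$ is \eqref{intro-main}.

A single external field can be made to work for infinitely many test
functions. Let $\nu_1,\nu_2,\ldots\in\D(\Omega)$ be linearly independent; for
instance, their span may be dense. After multiplying them by constants, assume
that $|\nu_j|\le2^{-j-2}\mu$ and $\|\nu_j\|_{C^j}\le2^{-j}$. Let
$t_1,t_2,\ldots$ be independent and uniform on $[-1,1]$, and consider the field
$V+\sum_jt_j\,g*\nu_j$. It does not depend on $N$, and it is smooth if $V$ is.

\begin{thm}\label{ae}
Let $\beta$ be fixed, or more generally bounded below. For almost every
$(t_j)_{j\ge1}$ there is a set of integers $N$ of natural density one along
which, for every $k$, the vector $(Y_j-\E_tY_j)_{j\le k}$ converges in law to
the centered Gaussian vector with covariance
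$(\inprod{\nu_j}{\nu_l}_g)_{j,l\le k}$.
\end{thm}

\begin{proof}
Let $D_{k,N}(t)$ be the Wasserstein distance between the two laws. Condition
on $(t_j)_{j>k}$ and apply Theorem \ref{main} with $\epsilon=1$ to the field
$V+\sum_{j>k}t_j\,g*\nu_j$. The normalization of the $\nu_j$ makes the
constant uniform in the conditioning. Thus the mean of $D_{k,N}^2$ is at most
$C_kN^{s/d-1}$, and $\sum_NN^{-1}D_{k,N}^2<\infty$ almost surely, for every
$k$. By Kronecker's lemma, the Ces\`aro means of $D_{k,N}^2$ tend to zero.
Hence so do those of $\sum_k2^{-k}\min(1,D_{k,N}^2)$. A non-negative sequence
with Ces\`aro limit zero tends to zero along a set of density one.
\end{proof}

\medskip
{\bf Example:} An exceptional field.

Consider the Coulomb gas with $V(x)=|x|^2/2$. Here $\mu$ is uniform on the
ball $\Omega$ of radius $(d-2)^{1/d}$. Let $w\ge0$ be a non-zero smooth
function with compact support in $(0,(d-2)^{1/d})$, and let
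$$\xi(x)=w(|x|)\,\Big|\frac x{|x|}-\frac{e_1}2\Big|^{-d}.$$
We show that there are $\beta_N\ge1$ for which \eqref{conj} fails.

Fix a configuration with $\sum_iw(|x_i|)\ge1$. Up to a constant factor, the
function $O\mapsto\sum_i\xi(Ox_i)$ on $SO(d)$ is the Poisson integral of
$\sum_iw(|x_i|)\delta_{x_i/|x_i|}$, evaluated at $O^{-1}e_1/2$. It is real
analytic. It is not constant, since otherwise this atomic measure would be
uniform on the sphere. So its law under Haar measure has no atoms.

For fixed $N$, the admissible weights and directions form a compact set.
Therefore the largest mass that any of these laws gives to an interval of
length $r$ tends to zero with $r$. Since $\P$ is rotation invariant, we can
choose $\beta_N\ge1$ so large that
$$\sup_{y\in\R}\P\big(|Y-y|\le N\big)\le\frac1N
+\P\Big(\sum_iw(|x_i|)<1\Big).$$
The last probability tends to zero, uniformly in $\beta\ge1$, by
\eqref{linear} and Lemma \ref{energy}. So no centering of $Y$ is tight.
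Theorem \ref{main} nevertheless applies to this field and these temperatures,
and shows that $t=0$ is exceptional.

\subsection{Test functions that reach the boundary}

Assume now, in addition to (A), that $\Omega$ is a bounded Lipschitz domain
and that $\{\zeta=0\}=\overline\Omega$. This holds in the preceding example.
Let $\xi_1,\ldots,\xi_k$ be arbitrary bounded smooth functions, no non-trivial
combination of which is constant on $\Omega$. A perturbation of the field may
now move the boundary of the gas, so we work throughout with the unperturbed
$\mu$.

Let $\H$ be the homogeneous Sobolev space of order $(s-d)/2$, with norm
$\|\cdot\|_g$, and let $\H_0$ be the closure of $\D(\Omega)$ in $\H$. Then
\begin{equation}\label{density}
\H_0=\{m\in\H:\ \supp m\subset\overline\Omega,\ m(1)=0\}.
\end{equation}
Indeed, for a Lipschitz domain and any real order, $C_c^\infty(\Omega)$ is
dense among the elements of the inhomogeneous Sobolev space that are supported
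in $\overline\Omega$ \cite[Theorem 3.29]{McL}. For such distributions the two
norms are equivalent, because $|q|^{s-d}$ is locally integrable and $\hat m$
is locally bounded by the inhomogeneous norm. The total mass of an approximant
can be corrected by a small multiple of a fixed bump function.

Let $\nu_j^*\in\H_0$ represent the bounded functional $m\mapsto m(\xi_j)$ on
$\H_0$, and define
\begin{equation}\label{Sigma2}
\Sigma_{jl}=\inprod{\nu_j^*}{\nu_l^*}_g.
\end{equation}
This matrix is positive definite by the assumption on the $\xi_j$. In the
Coulomb case, duality gives
$$\Sigma_{jj}=\frac1{c_d}\min\Big\{\int_{\R^d}|\nabla\phi|^2:\
\phi-\xi_j\text{ is constant on }\Omega\Big\}.$$
This is the energy of a harmonic extension, as in the planar results
\cite{RV,AHM,LS}.

Let $\epsilon=\epsilon_N\to0$ with $\delta/\epsilon^2\to0$. By Lemma
\ref{energy}, uniformly for $t\in[-\epsilon,\epsilon]^k$,
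\begin{equation}\label{small}
\E_t\En\le C\epsilon^2.
\end{equation}

We first verify condition (iii) with $a_3=o(\epsilon)$. Let $u_N\to u$ in
$[-1,1]^k$, put $t=\epsilon u_N$, and consider the signed measures
$m_N=\epsilon^{-1}\E_tf$. By compactness of the cube, it is enough to show
that $m_N(\xi_j)\to-(\Sigma u)_j$.

By \eqref{small} and convexity, $\iint g_\eta\,dm_N\,dm_N\le C$. By
\eqref{parseval}, $\hat g_\eta$ increases to $\hat g$ as $\eta\downarrow0$,
and $\hat g_\eta(q)\ge c(1+|q|)^{-d-1}$. So every subsequence of $(m_N)$ has a
further subsequence converging weakly in the Sobolev space of order
$-(d+1)/2$. Its limit $m$ lies in $\H$, by lower semicontinuity and monotone
convergence.

Outside any fixed neighborhood of $\overline\Omega$, the function $\zeta$ is
bounded below by a positive constant. By \eqref{small}, $|m_N|$ has mass
$O(\epsilon)$ there. It follows that $m$ is supported in $\overline\Omega$,
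and that $m_N(\phi)\to m(\phi)$ along the subsequence for every bounded smooth
$\phi$. In particular $m(1)=0$, so $m\in\H_0$ by \eqref{density}.

To identify $m$, let $\nu\in\D(\Omega)$ and let $\psi$ be the corresponding
vector field. We have
$$\partial_\psi H_t=\partial_\psi H+\int\nu\xi_t
+\int\psi\cdot\nabla\xi_t\,df.$$
Thus \eqref{moments} under $\P_t$, together with \eqref{first},
\eqref{linear} and \eqref{small}, gives
$$\E_t\int g*\nu\,df+\int\nu\xi_t=O(\epsilon^2).$$
Divide by $\epsilon$ and pass to the limit to obtain
$\inprod{m}{\nu}_g=-\sum_lu_l\inprod{\nu_l^*}{\nu}_g$. Since $\D(\Omega)$ is
dense in $\H_0$, we get $m=-\sum_lu_l\nu_l^*$. Hence
$m(\xi_j)=-(\Sigma u)_j$, as required.

For conditions (i) and (ii), fix $\tau>0$, choose $\nu_j\in\D(\Omega)$ with
$\|\nu_j-\nu_j^*\|_g\le\tau$, and use the corresponding fields $U_j$. By
\eqref{T}, \eqref{linear} and \eqref{small},
$$\E_t\big|T_{jl}-\inprod{\nu_j}{\nu_l^*}_g\big|=o(1).$$
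Since $\partial_{\psi_j}^2H_t=\partial_{\psi_j}^2H+O(\epsilon)$, formulas
\eqref{moments} and \eqref{second} similarly give
$\E_tS_j^2=\|\nu_j\|_g^2+o(1)$. Therefore
$$\E_tS_j^2-2\E_tT_{jj}+\Sigma_{jj}=\|\nu_j-\nu_j^*\|_g^2+o(1).$$
These estimates are uniform in $t$. So Theorem \ref{abs2} applies with
$a_1=\tau\sqrt{k\tr\Sigma}+o(1)$, $a_2=k\tau^2+o(1)$ and $a_3=o(\epsilon)$.
Letting $N\to\infty$ and then $\tau\to0$ proves the last theorem.

\begin{thm}\label{boundary}
Assume {\rm(A)}, with $\Omega$ a bounded Lipschitz domain and
$\{\zeta=0\}=\overline\Omega$. Let $\xi_1,\ldots,\xi_k$ be bounded smooth
functions that are linearly independent modulo constants on $\Omega$. Define
$W_t$ as in Theorem \ref{main} and $\Sigma$ by \eqref{Sigma2}. If
$\epsilon_N\to0$ and $(1+\beta^{-1})N^{s/d-1}=o(\epsilon_N^2)$, then
$$\Av_{\epsilon_N}\,d_W(W_t,\Sigma^{1/2}Z)^2\longrightarrow0.$$
If $k=1$, the same holds with $d_{TV}$ in place of $d_W$.
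\end{thm}

\noindent{\bf Remark:} For the Coulomb gas in the quadratic field, at any
fixed temperature and in any dimension $d\ge3$, Theorem \ref{boundary} covers
every bounded smooth linear statistic that is not constant on $\Omega$, for
any perturbation size with $N^{-1/d}\ll\epsilon_N\ll1$. The limiting
covariance is that of the unperturbed field.

\end{document}
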